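\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}\newcommand{\F}{\mathcal F}\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}\newcommand{\U}{\mathcal U}\newcommand{\Oc}{\mathcal O}
\newcommand{\Pb}{\mathbb P}
\newcommand{\ch}{\mathrm{ch}}\newcommand{\Td}{\mathrm{Td}}\newcommand{\CH}{\mathrm{CH}}
\newcommand{\wt}{\widetilde}\newcommand{\ov}{\overline}\newcommand{\uf}{\underline f}
\newcommand{\sect}[1]{\bigskip\noindent{\bf #1}\par\nobreak}
\newcommand{\nr}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\smallskip\noindent{\it Proof.}\ }
\newcommand{\qd}{\hfill q.e.d.}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Non-archimedean analytic torsion as a limit of analytic torsion forms}

\bigskip\bigskip

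In this paper we show that the non-archimedean analytic torsion current of Gillet and Soul\'e [GS2] is the limit, under degeneration, of the analytic torsion forms of Bismut and K\"ohler [BK]. This gives the leading term of the asymptotics of these forms in every degree. The main new tool is a pair of estimates for the $L^2$-metric on the direct image of an arbitrary hermitian vector bundle.

Let $K$ be the function field of a complex curve, and $t$ a local parameter at one of its points. A smooth projective variety $Y$ over $K$ is a family of complex manifolds $Y_t$. It is also a variety over a discretely valued field. In that setting Bloch, Gillet and Soul\'e [BGS] defined currents as systems of cycle classes on the special fibers of models, and metrics as extensions of bundles to models. To a map $f:X\to Y$ and a metrized bundle $E$ on $X$, the paper [GS2] attaches such a current $\theta$. It is called analytic torsion there because it obeys the same formal rules as the torsion $T_t$ of the maps $X_t\to Y_t$.

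We prove that the algebraic object computes the analytic one. Suppose that the hermitian metrics on $E$, on $Tf$ and on a complex representing $Rf_*E$ extend to models. Then, for every closed form $\omega$ on any model of $Y$,
$$\int_{Y_t}T_t\,\omega=\langle\theta,\omega\rangle\log|t|^{-2}+\text{constant}+o(1)$$
(Th.~1). The map $f$ and the bundle $E$ are arbitrary; when $f$ is not smooth, $T_t$ is the generalized torsion of [BFL2].

The forms of [BK] are defined with the $L^2$-metric on the direct images, which in general extends to no model. We show that, after an alteration, the $L^2$-metric on $f_*E$ has logarithmic growth with respect to a canonical extension of this bundle, and that its curvature is bounded above by a Poincar\'e metric (Th.~2). No positivity is assumed. It follows that its Chern forms are integrable and represent algebraic classes (Cor.~1). The canonical extension is a non-archimedean $L^2$-metric, and with it the formula above holds for the forms of [BK], up to $O(\log\log|t|^{-1})$ (Th.~3). This applies to all $f$-acyclic bundles, to families of curves, and to Nakano semipositive twists of the relative canonical bundle. Both formulae extend to families with any number of parameters (Th.~4).

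In degree zero the subject is the singularity of Quillen metrics and of the Ray--Singer torsion. It was studied by Bismut and Bost [BB], Bismut [Bi], Yoshikawa [Y1], [Y2], and Eriksson, Freixas and Mourougane [EFM]; for Quillen metrics in several parameters see [EF]. Non-archimedean limits are also known for Deligne pairings [BHJ], Monge--Amp\`ere measures [Fa] and local heights [N]. We know of no earlier result of this kind for torsion forms of positive degree. Corollary~1 is due to Mumford [Mu] for automorphic bundles and to Koll\'ar [Ko] for Hodge bundles. The growth of $L^2$-metrics on adjoint direct images was studied by Takayama [Ta].

Two limits of the results should be stated. The residue characteristic is zero throughout. And we prove nothing about the $L^2$-metrics on the intermediate direct images of a bundle without positivity; such bundles are covered only when the metric on $Rf_*E$ extends to a model.

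In \S1 we define the convergence of complex currents to a non-archimedean one. We prove it for Bott--Chern classes in \S2 and for the torsion in \S3. The estimates on $L^2$-metrics occupy \S4, and in \S5 we deduce from them bounds on Chern and Bott--Chern forms. In \S6 we apply these to the forms of [BK].

\sect{1. Currents}

\nr{1.1.} Let $S$ be a smooth projective complex curve, $K$ its function field, and $t\in K$ a local parameter at a point $0\in S$. Varieties over $K$ will be smooth and projective. A {\it model} of $Y$ is a projective manifold $\Y$ with a flat map $g:\Y\to S$ of generic fiber $Y$, such that the fiber $\Y_0$ is supported on a divisor with simple normal crossings. Only a neighborhood of $\Y_0$ will matter. By Hironaka's theorem, the models over $\Oc_{S,0}$ used in [BGS] and [GS2], their maps and their bundles all come from such manifolds. We write $Y_t$ for the fiber over a small $t\neq0$.

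Chow groups have rational coefficients. A {\it current} $\eta$ on $Y$ is a family of classes $\eta_\Y\in\CH_*(\Y_0)$, one for each model, compatible with direct images. A class on a single model defines a current by pull-back. Currents are covariant in $Y$, and can be multiplied by characteristic classes of bundles on models [BGS]. Let $i:\Y_0\to\Y$ be the inclusion. For $a$ and $b$ in $\CH_*(\Y_0)$ we have
\begin{equation}\label{stokes}
a\cdot i_*b=i_*a\cdot b\quad\text{in }\CH_*(\Y_0),
\end{equation}
both sides being the intersection product with supports.

\nr{1.2.} On a complex manifold, forms and currents will be real, and sums of terms of type $(p,p)$. We normalize $dd^c$ by $dd^c\log|t|^2=\delta_0$.

A {\it test form} on $Y$ is a closed $C^\infty$ form $\omega$ defined near the special fiber of some model $\Y$. We let $\langle\eta,\omega\rangle$ be the integral of $\omega$ on the cycle class $\eta_\Y$. It is unchanged when $\omega$ is pulled back to another model.

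Let $\eta_t$ be currents on the manifolds $Y_t$, given modulo the images of $\partial$ and $\ov\partial$. We say that $\eta_t$ {\it converges} to $\eta$ if, for every test form $\omega$, the function
$$\int_{Y_t}\eta_t\,\omega-\langle\eta,\omega\rangle\log|t|^{-2}$$
has a finite limit at $t=0$. Test forms can be pulled back and multiplied. Therefore convergence is preserved by direct images, and by products with characteristic forms of hermitian bundles on models.

\nr{1.3. Lemma 1.} {\it Let $g:Z\to B$ be a projective surjective map of connected quasi-projective manifolds, of relative dimension $d$. Let $B'\to B$ be a modification, with $B'$ smooth, such that the strict transform $g':Z'\to B'$ is flat. If $\gamma$ is a closed $(d+1,d+1)$-form on the inverse image in $Z$ of an open subset of $B$, the current $g'_*\gamma$ has continuous local potentials.}

\smallskip
When $B$ is a curve we may take $B'=B$.

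\pf Let $\kappa$ be a Fubini--Study form on $Z$. The current $g'_*\kappa^{d+1}$ is the curvature of a Deligne pairing, whose metric is continuous since $g'$ is flat and projective [Mo]. Locally on $B$, the forms $C\kappa^{d+1}\pm\gamma$ are strongly positive for large $C$. Their direct images have plurisubharmonic potentials $v_+$ and $v_-$. These are upper semicontinuous and their sum is continuous, so both are continuous. \qd

\nr{Lemma 2.} {\it Let $\sigma$ be a non zero rational section of a hermitian line bundle $\ov L$ on a model $\Y$, and $V$ the part of its divisor supported in $\Y_0$. For every test form $\gamma$ on $\Y$, the function}
$$\int_{Y_t}\log\|\sigma\|^2\,\gamma-\Big(\int_V\gamma\Big)\log|t|^2$$
{\it has a finite limit at $t=0$.}

\pf The first integral $u(t)$ is continuous for small $t\ne0$, as one sees by making ${\rm div}(\sigma)$ a relative normal crossing divisor there. If $H$ is the horizontal part of ${\rm div}(\sigma)$, the Poincar\'e--Lelong formula gives, near $0$,
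$$dd^cu=\Big(\int_V\gamma\Big)\delta_0+g_*(\gamma\,\delta_H)-g_*(\gamma\,c_1(\ov L)).$$
Apply Lemma 1 to $\Y$ and to resolutions of the components of $H$. \qd

\sect{2. Bott--Chern classes}

\nr{2.1.} A {\it hermitian model} of a bundle $E$ on $X$ is an extension of $E$ to a model of $X$, together with a $C^\infty$ hermitian metric. We identify it with its pull-backs to other models. It gives a hermitian metric on each $E_t$. Forgetting the hermitian metric, it also gives a metric on $E$ in the sense of [GS2].

Let $\phi=\ch$ or $\Td-1$, and let $C$ be a bounded acyclic complex of metrized bundles. In each of the two theories there is a secondary class $\wt\phi(C)$ ([BiGS], [GS1], and [GS2], Prop.~2). It commutes with pull-back, and it vanishes when $C$ is split compatibly with the metrics. It satisfies $dd^c\wt\phi(C)=\phi(C)$ on a complex manifold, and $i_*\wt\phi(C)=\phi(C)$ in the Chow ring of a model.

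\nr{Proposition 1.} {\it Let $C$ be a bounded acyclic complex of bundles on $X$, with a hermitian model of each term. Then $\wt\phi(C_t)$ converges to $\wt\phi(C)$.}

\pf Both classes are constructed in the papers just cited by a deformation over $\Pb^1$. We carry out the two constructions at once.

Let $G$ be a bundle on $X\times\Pb^1$. We claim that any hermitian models $\G^a$ of its restrictions to $X\times\{a\}$, $a=0,\infty$, are induced by a hermitian model of $G$. Choose a model $\X$ carrying both $\G^a$, and an extension $\G$ of $G$ to a model $\W$ dominating $\X\times\Pb^1$. The closures $\W^a$ of $X\times\{a\}$ are disjoint, and we may assume they are models of $X$. After multiplying $\G$ by a power of $t$ we have, near the special fiber,
$$t^N\G|_{\W^a}\subset\G^a\subset\G|_{\W^a}$$
for some $N$. The sections of $\G$ whose restrictions lie in $\G^0$ and $\G^\infty$ form a coherent sheaf, which contains $t^N\G$ and maps onto each $\G^a$. On a suitable higher model its inverse image modulo torsion is locally free. The restriction of this bundle to the new $\W^a$ maps onto $\G^a$ and has the same rank, so it is $\G^a$. The hermitian metrics extend by a partition of unity, and the claim follows.

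Now let $Z^n\subset C^n$ be the kernel of the differential. On $X\times\Pb^1$ put
$$G^n=\big((C^n\oplus Z^n(\infty))/Z^n\big)(-n\infty),$$
with $Z^n$ embedded diagonally. This is an extension of $Z^{n+1}(-n\infty)$ by $Z^n((1-n)\infty)$. Hence the $G^n$ form an acyclic complex $G$, equal to $C$ at $0$ and split at $\infty$. By the claim, they have hermitian models on some $\W$ which are the given ones at $0$ and are compatible with the splitting at $\infty$.

Let $p:\W\to\X$ be the projection and $z$ the coordinate of $\Pb^1$. Near the special fiber ${\rm div}(z)=\W^0-\W^\infty+V$, with $V$ vertical. The product of $\wt\phi(G)$ with this principal divisor is zero. By functoriality and (\ref{stokes}) we get
$$\wt\phi(C)=-p_*(\phi(G)\cdot V).$$
On the complex side, integrating $dd^c\wt\phi(G_t)=\phi(G_t)$ against $\log|z|^2$ gives
\begin{equation}\label{transg}
\wt\phi(C_t)=\int_{\Pb^1}\log|z|^2\,\phi(G_t).
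\end{equation}
We may assume that the test form $\omega$ is defined on $\X$. Lemma 2, with $\sigma=z$ and $\gamma=\phi(G)\,p^*\omega$, ends the proof. \qd

\nr{2.2.} A hermitian model of an object of $D^b(X)$ is a bounded complex of bundles representing it, with a hermitian model of each term. Two of them, $h$ and $h'$, give in both theories classes $\wt\ch(h,h')$ and $\wt\Td(h,h')$. These transgress $\ch(h)-\ch(h')$ and $\Td(h)-\Td(h')$, and satisfy the cocycle relation ([GS2], 2.4, and [BFL1]). If $C\to C'$ is a quasi-isomorphism with cone $Q$, then
$$\wt\ch(C',C)=\wt\ch(Q),\qquad\wt\Td(C',C)=\Td(C)\,\wt{(\Td-1)}(Q).$$
Any two representatives receive quasi-isomorphisms from a third. So Proposition 1 and 1.2 show that the complex classes $\wt\ch(h,h')$ and $\wt\Td(h,h')$ converge to the non-archimedean ones.

When the cohomology sheaves $H^q$ are locally free, we also accept as a hermitian model a family of hermitian models of the $H^q$. It is compared with a complex $C$, as usual, by the alternating sum of the classes $\wt\ch$ of the sequences
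$$0\to Z^q\to C^q\to B^{q+1}\to0,\qquad0\to B^q\to Z^q\to H^q\to0 .$$
Convergence follows again from Proposition 1.

\sect{3. Direct images}

\nr{3.1.} We recall the definition of $\theta$. Let $f:X\to Y$ be a map of varieties over $K$, induced by a map of models $\uf:\X\to\Y$, and let $\E$ be a bundle on $\X$ extending $E$. Consider another such map $\uf':\X'\to\Y'$, and maps of models $\pi:\X'\to\X$ and $p:\Y'\to\Y$ with $\uf\pi=p\uf'$. Let $Q$ be the cone of
$$Lp^*R\uf_*\E\to R\uf'_*\pi^*\E .$$
Write $\Td(\pi)$ for the Todd class of the tangent complex $T\pi$. This complex is acyclic on $X$, and we put $\Td_0(\pi)=\wt{(\Td-1)}(T\pi)$. By [GS2], Prop.~4, the classes
\begin{equation}\label{theta}
\theta_{\Y'}=\wt\ch(Q)\Td(p)+p^*\ch(R\uf_*\E)\Td_0(p)-\uf'_*\big[\pi^*(\ch(\E)\Td(\uf))\Td_0(\pi)\big]
\end{equation}
define a current $\theta$ on $Y$. Given any metrics $h_f$ on $Tf$ and $h$ on $Rf_*E$, we set
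\begin{equation}\label{thetah}
\theta(h_f,h)=\theta+f_*\big(\ch(\E)\,\wt\Td(h_f,T\uf)\big)-\wt\ch(h,R\uf_*\E).
\end{equation}
The direct image of $(E,\E,0)$ defined in [GS2], Th.~1, is then the class of $(Rf_*E,h,\theta(h_f,h))$.

\nr{Lemma 3.} {\it The component on $\Y'$ of $\theta(T\uf',R\uf'_*\pi^*\E)$ is zero.}

\pf This component is $\theta_{\Y'}+\uf'_*(\pi^*\ch(\E)\,\wt\Td(T\uf',T\uf))-\wt\ch(Q)$. Comparing both tangent complexes with that of $\uf\pi=p\uf'$ ([GS2], (44) and (45)), we find
$$\wt\Td(T\uf',T\uf)=\Td_0(\pi)\,\pi^*\Td(\uf)-\uf'^*\Td_0(p)\,\Td(\uf').$$
The first term cancels the last one in (\ref{theta}). By the projection formula and the Riemann--Roch theorem for $\uf'$, the second contributes $-\ch(R\uf'_*\pi^*\E)\Td_0(p)$. There remains
$$\wt\ch(Q)\,(\Td(p)-1)-\ch(Q)\,\Td_0(p),$$
which vanishes by (\ref{stokes}). \qd

\nr{3.2.} Let now $f$ be a projective map of quasi-projective complex manifolds, $\ov E$ a hermitian bundle, and $h_f$, $h$ hermitian structures on $Tf$ and $Rf_*E$ [BFL1]. Burgos, Freixas and Li\c tcanu [BFL2] define a class of currents $T(h_f,h)$, modulo $\partial$ and $\ov\partial$. After a change of normalization it has the following properties.

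\smallskip
(T1) $dd^cT(h_f,h)=f_*(\ch(\ov E)\Td(h_f))-\ch(h)$.

(T2) It has a representative whose wave front set consists of covectors killed by the transpose of $df$, and it commutes with base changes transverse to $f$.

(T3) $T(h_f,h)-T(h'_f,h')=f_*(\ch(\ov E)\,\wt\Td(h_f,h'_f))-\wt\ch(h,h')$.

(T4) Assume that $f$ is smooth, $h_f$ is the restriction of a K\"ahler metric, the $R^qf_*E$ are locally free, and $h$ is given by their $L^2$-metrics. Then $T(h_f,h)$ is the class of the analytic torsion form of [BK], normalized so that (T1) holds.

\nr{3.3. Theorem 1.} {\it Let $f:X\to Y$ be any map of varieties over $K$ and $E$ any bundle on $X$. Choose hermitian models $\ov\E$, $h_f$ and $h$ of $E$, $Tf$ and $Rf_*E$. Then the torsion $T_t(h_f,h)$ of $X_t\to Y_t$ converges to the current $\theta(h_f,h)$.}

\pf Let $\omega$ be a test form. Choose $\uf':\X'\to\Y'$ as in 3.1, with $\omega$ defined on $\Y'$, and let $g:\Y'\to S$ be the projection. Put hermitian metrics on the complex $T\X'\to\uf'^*T\Y'$ and on a complex of bundles representing $R\uf'_*\pi^*\E$. We get hermitian models $h'_f$ and $h'$, and a torsion current $T'$ on the whole manifold $\Y'$.

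For small $t\neq0$ the inclusion of $Y_t$ is transverse to $\uf'$. By (T2), the distribution $u=g_*(T'\omega)$ is a smooth function on a punctured disc, equal there to $\int_{Y_t}T_t(h'_f,h')\,\omega$. By (T1), on the whole disc $dd^cu$ is a sum of direct images of closed $C^\infty$ forms on $\X'$ and $\Y'$. Lemma 1 shows that $u$ is continuous at $0$.

By (T3), 2.2 and 1.2, the difference $T_t(h_f,h)-T_t(h'_f,h')$ converges to $\theta(h_f,h)-\theta(h'_f,h')$. Finally $\langle\theta(h'_f,h'),\omega\rangle=0$ by Lemma 3. \qd

\sect{4. $L^2$-metrics}

\nr{4.1.} In this section and the next there is no base curve. Let $Z$ be a projective manifold. Let $\sigma_1,\dots,\sigma_k$, $k\ge1$, be non zero holomorphic sections of hermitian line bundles, scaled so that $\ell_i=-\log\|\sigma_i\|^2\geq e$. Put
$$Z^\circ=\{\sigma_1\cdots\sigma_k\neq0\},\qquad\psi=\sum_i\log\ell_i .$$
On $Z^\circ$ the form $dd^c\ell_i$ is the restriction of a smooth form on $Z$, and
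\begin{equation}\label{poinc}
-dd^c\log\ell_i=-\ell_i^{-1}dd^c\ell_i+\ell_i^{-2}\,d\ell_i\wedge d^c\ell_i .
\end{equation}

Let $\F$ be a bundle on $Z$ with a smooth metric $h_0$. A metric $h$ on $\F$ over a dense Zariski open set will be called {\it tame} if there are such sections, a K\"ahler form $\kappa$ on $Z$ and a constant $c>0$ such that $h$ is smooth on $Z^\circ$ and satisfies there
\begin{equation}\label{A}
e^{-c\psi}h_0\leq h\leq e^{c\psi}h_0,
\end{equation}
\begin{equation}\label{B}
dd^c\log\|u\|_h^2\geq-(\kappa-c\,dd^c\psi)
\end{equation}
for every local holomorphic section $u$ without zeros. By (\ref{poinc}) we are free to add sections to the list.

Let $F$ be an algebraic bundle, with a metric, on a dense open subset $\U$ of a projective manifold $\Y$. A {\it tame extension} of $F$ consists of a generically finite surjective map $\mu:Z\to\Y$ from a projective manifold, and a bundle $\F$ on $Z$, generically identified with $\mu^*F$, on which the metric is tame.

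A rational function bounded by a power of $\prod\ell_i$ has no pole. Therefore (\ref{A}) determines $\F$ when $\mu$ is given, and implies $\F=\mu^*F$ on $\mu^{-1}(\U)$. Tameness is preserved under pull-back by any map whose image meets $Z^\circ$, and under restriction to a subbundle. Since a generic subbundle of $\F$ extends to a subbundle on a modification of $Z$, an algebraic subbundle of $F$ has a tame extension when $F$ has one.

\nr{4.2.} Let $f:\X\to\Y$ be a surjective map of projective manifolds, with connected fibers and relative dimension $n$. Let $\U\subset\Y$ be a dense open set over which $f$ is smooth, and $E$ a bundle on $f^{-1}(\U)$ whose direct images $R^qf_*E$ are locally free. Choose metrics on $E$ and on $Tf$. Assume that both extend, as hermitian bundles, to some smooth projective compactification of $f^{-1}(\U)$.

For instance, the metric induced on $Tf$ by a K\"ahler form on $\X$ has this property, since $Tf$ extends to a subbundle of the inverse image of $T\X$ on a modification of $\X$.

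\nr{Theorem 2.} {\it i) The bundle $f_*E$ and the dual of $R^nf_*E$, with their $L^2$-metrics, have tame extensions.}

{\it ii) Assume that the metric on $Tf$ comes from a K\"ahler form on $\X$, and that $\ov E=\ov\Omega{}^n_f\otimes\ov\xi$, where $\ov\xi$ is a Nakano semipositive bundle on $\X$. Then every $R^qf_*E$, with its $L^2$-metric, has a tame extension.}

\nr{4.3.} We begin with $f_*E$. Write $\ov E=\ov\Omega{}^n_f\otimes\ov\xi$. After modifying $\X$, the hermitian bundle $\ov\xi$ is defined on all of $\X$. A $\xi$-valued $n$-form $u$ on a fiber defines a measure $|u\wedge\ov u|$, and, up to a constant factor,
$$\|u\|^2=\int_{X_y}|u\wedge\ov u| .$$
Neither the space of such holomorphic forms nor this norm changes when the fiber is blown up.

We use the semistable reduction theorem conjectured in [AK] and proved in [ALT]. It provides an alteration $\Y'\to\Y$ and a modification $\X'$ of the main component of $\X\times_\Y\Y'$, both projective manifolds, and a divisor $D\subset\Y'$ with simple normal crossings, with the following property. Near each point of $\X'$ the map $f':\X'\to\Y'$ is given in suitable coordinates by
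\begin{equation}\label{ss}
y_i=\prod_{j\in J_i}x_j,
\end{equation}
where the $J_i$ are disjoint and non empty, and $y_i=0$ is a branch of $D$ whenever $|J_i|>1$. In particular $f'$ is flat, with reduced fibers.

In such a chart let $I$ be the set of $i$ with $|J_i|>1$, and $J$ the union of the $J_i$ for $i\in I$. We fix finitely many charts, each defined on a neighborhood of the polydisc $|x_j|\leq1/2$, such that the polydiscs $|x_j|<1/4$ cover $\X'$. The relative dualizing sheaf $\omega_{f'}$ is generated in a chart by the form $\nu$ which is the product of the $dx_j/x_j$ for $j\in J$, with one index omitted from each $J_i$, and of the $dx_j$ for the variables absent from (\ref{ss}).

Let $\V=\omega_{f'}\otimes\xi$, with any smooth metric. On a dense open subset of $\Y'$ the inverse image of $f_*E$ is $f'_*\V$, with the norm above. We take for the $\sigma_i$ equations of the components of $D$, and further sections as needed to remain in this open set. The letter $C$ denotes various positive constants.

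\nr{4.4.} Let us prove (\ref{A}). For $y\notin D$ and $u\in H^0(X'_y,\V)$ we have
\begin{equation}\label{sup}
C^{-1}\sup_{X'_y}|u|^2\leq\|u\|^2\leq C\,e^{n\psi(y)}\sup_{X'_y}|u|^2 .
\end{equation}
Indeed, the mass of $|\nu\wedge\ov\nu|$ on the part of the fiber lying in a chart is at most $C\prod_{i\in I}(\log|y_i|^{-2})^{|J_i|-1}$. This gives the upper bound. For the lower one, start from a point $x$ of the fiber with $|x_j|<1/4$. Multiply $x_j$ by $e^{\zeta_j}$ for $j\in J$, where $\sum_{j\in J_i}\zeta_j=0$ for each $i\in I$, and translate the absent variables. This embeds in the fiber a ball of fixed radius centered at $x$, on which $\nu$ is the standard holomorphic volume form. The mean value inequality gives $|u(x)|^2\leq C\|u\|^2$.

Next choose a presentation of the dual of $\V$ by sums of very negative line bundles, and dualize it. We get a sequence $0\to\V\to\V^0\to\V^1$, exact on every fiber, where $\V^0$ and $\V^1$ have no higher cohomology on the fibers. The sheaves $K^a=f'_*\V^a$ are locally free, and for {\it every} $y\in\Y'$
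$$H^0(X'_y,\V)=\ker(K^0_y\to K^1_y).$$
Let $Z\to\Y'$ be a smooth modification on which the generic kernel extends to a subbundle $\F$ of $K^0$. Each vector $u$ of $\F$ is then a section of $\V$ on a fiber of $f'$.

Consider the function $\sup|u|$ on the total space of $\F$. It is upper semicontinuous because $f'$ is proper, and lower semicontinuous because $f'$ is open. It vanishes only on the zero section because the fibers are reduced. As $Z$ is compact, it is equivalent to any smooth metric on $\F$. With (\ref{sup}) this proves (\ref{A}).

\nr{4.5.} Let us prove (\ref{B}). Choose smooth functions $\rho_\alpha$, supported in the polydiscs $|x_j|<1/2$ of our charts, with $\sum\rho_\alpha^2=1$. Let $u$ be a holomorphic section of $\V$ over an open subset of $\Y'-D$. Then $\|u\|^2=\sum N_\alpha$, where
$$N_\alpha(y)=\int_{X'_y}\rho_\alpha^2\,|u\wedge\ov u| .$$

In the chart $\alpha$ write $u=\nu\otimes a$, with $a$ a holomorphic section of $\xi$. Put $L_j=\log|x_j|^{-2}\geq1$, and consider the closed positive form
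$$\Omega=\sqrt{-1}\sum_{j\in J}\frac{dx_j\wedge d\ov x_j}{|x_j|^2L_j^2}+\sqrt{-1}\sum_{j\notin J}dx_j\wedge d\ov x_j .$$
In the coordinates $\log x_j$, $j\in J$, the metric $\Omega$ is diagonal with coefficients $L_j^{-2}$, and the fibers are affine subspaces. Hence on the fibers $|\nu\wedge\ov\nu|=w\,\Omega^n$, where $w$ is a constant multiple of
$$\prod_{i\in I}\frac{\prod_{j\in J_i}L_j^2}{\sum_{j\in J_i}L_j^2}.$$

We measure forms with $\Omega$. Since $|\partial L_j|\leq CL_j$ and $\partial\ov\partial L_j=0$, the forms $\partial\log w$ and $\partial\ov\partial\log w$ are bounded. Since $\Omega$ dominates a multiple of the euclidean metric, so are $\partial\rho_\alpha$, $\partial\ov\partial\rho_\alpha$ and the curvature $\Theta$ of $\ov\xi$. Let $b=\rho_\alpha w^{1/2}$. For a tangent vector $v$ of type $(1,0)$,
$$\partial_v\ov\partial_v(b^2|a|^2)\geq|a|^2\,\partial_v\ov\partial_vb^2-4|b|\,|\partial_vb|\,|a|\,|\nabla_va|+b^2\big(|\nabla_va|^2-\langle\Theta_{v\ov v}a,a\rangle\big).$$
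The middle term is at least $-b^2|\nabla_va|^2-4|\partial_vb|^2|a|^2$. The derivative of $a$ thus disappears, and
$$dd^c(b^2|a|^2)\geq-C\,w|a|^2\,\Omega .$$
Now $N_\alpha=f'_*(b^2|a|^2\Omega^n)$ and $\Omega$ is closed. Therefore
\begin{equation}\label{Nalpha}
dd^cN_\alpha\geq-C\,f'_*(w|a|^2\,\Omega^{n+1}),
\end{equation}
the integral being taken on the support of $\rho_\alpha$.

Evaluate this on a tangent vector $v$ of $\Y'$. The form $\Omega^{n+1}$ gives a constant times $|v^H|^2\Omega^n$, where $v^H$ is the lift of $v$ orthogonal to the fiber. This is the shortest lift, so by (\ref{ss})
$$|v^H|^2=\sum_{i\in I}\frac{|dy_i(v)|^2}{|y_i|^2\sum_{j\in J_i}L_j^2}+\sum_{i\notin I}|dy_i(v)|^2 .$$
But $\sum_{j\in J_i}L_j=\log|y_i|^{-2}$. Hence $|v^H|$ is bounded, uniformly on the fiber, by a constant times the length of $v$ in a Poincar\'e metric of $\Y'-D$. By (\ref{poinc}), such a metric is at most $C(\kappa-dd^c\psi)$ for a large K\"ahler form $\kappa$. Summing (\ref{Nalpha}) over $\alpha$ we obtain
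$$dd^c\|u\|^2\geq-C\,\|u\|^2(\kappa-dd^c\psi),$$
with $C$ independent of $u$. At a given point we may multiply $u$ by an invertible holomorphic function on the base so that $d\|u\|^2=0$ there. This does not change $dd^c\log\|u\|^2$, and (\ref{B}) follows.

\nr{4.6.} By Serre duality, the dual of $R^nf_*E$ is isometric, up to a constant, to $f_*(\Omega^n_f\otimes E^\vee)$. This ends the proof of i).

For ii) let $N=\dim\X$. Takegoshi ([Tk], Th.~5.2) constructs on all of $\Y$ an $\Oc_\Y$-linear section
$$R^qf_*(\Omega^N_\X\otimes\xi)\to f_*(\Omega_\X^{N-q}\otimes\xi)$$
of the product with the $q$-th power of the K\"ahler form. It is algebraic since $\Y$ is projective. Mourougane and Takayama ([MT], \S\S4--5) show that on $\U$, after division by a volume form of the base, it gives an injection
$$R^qf_*(\Omega^n_f\otimes\xi)\to f_*(\Omega_f^{n-q}\otimes\xi)$$
which preserves the $L^2$-metrics up to a constant. On each fiber it sends a class to the Hodge star of its harmonic representative. The target has a tame extension by i), hence so has the source, by 4.1. Theorem 2 is proved.

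\sect{5. Chern forms of tame metrics}

\nr{5.1.} Let $h$ be a tame metric on $\F$, with the notation of 4.1, and put $\ell=\sum\ell_i$.

\nr{Proposition 2.} {\it i) Every polynomial in the Chern forms of $h$ is integrable on $Z$. It defines a closed current, which represents the same polynomial in the Chern classes of $\F$.}

{\it ii) There is a constant $C$ with the following property. Let $M\subset Z$ be a closed submanifold of dimension $d$, in which $M\cap Z^\circ$ is dense, and assume that $h$ extends to a smooth metric on $\F|_M$. For every closed form $\omega$ on $M$,}
$$\Big|\int_M\wt\ch(h,h_0)\,\omega\Big|\leq C\,\sup_M|\omega|\int_M\log\ell\ \kappa^d .$$

The proof passes to line bundles by means of Segre forms, as in [LRRS], and then uses finite energy potentials, as in the Chern--Weil theory of singular line bundles [BBHJ].

\nr{5.2.} Let $P$ be the bundle of lines in $\F$. Let $a$ and $a_0$ be the first Chern forms of $\Oc(1)$ for $h$ and $h_0$. Then $a=a_0+dd^c\varphi$, where $\varphi=\log(\|u\|_h^2/\|u\|^2_{h_0})$. By (\ref{A}) and (\ref{B}),
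\begin{equation}\label{phi}
|\varphi|\leq c\psi,\qquad dd^c(\varphi-c\psi)\geq-a_0-\kappa .
\end{equation}
Indeed (\ref{B}) gives the second inequality on the vectors which are not tangent to the fibers of $P$, and these are dense.

The direct images of the powers of $a$ are the Segre forms of $h$, and their sum is the inverse of the total Chern form [Mou]. Let $m=\dim Z$, and let $Q$ be the fiber product of $m$ copies of $P$ over $Z$. Denote by $a_j$, $a_{0,j}$, $\varphi_j$ the pull-backs from the $j$-th factor. Every polynomial in the Chern forms of $h$ is then the direct image of a universal polynomial in $a_1,\dots,a_m$.

Replace the factors $a_j$ by $a_{0,j}$ one at a time. We see that $\ch(h)-\ch(h_0)$ is $dd^c$ of the direct image of a universal combination of terms
\begin{equation}\label{terms}
\varphi_j\cdot(\text{monomial in the }a_i\text{ and }a_{0,i}).
\end{equation}
This transgression is functorial and vanishes when $h=h_0$. So it represents $\wt\ch(h,h_0)$: interpolate the two metrics over $\Pb^1$ and compute both classes as in (\ref{transg}).

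\nr{5.3.} On $Q$ consider the functions
$$u_0=-c\psi,\qquad u_j=\varphi_j-c\psi\quad(1\le j\le m),\qquad v_R=3ck\log(\ell^{-1}+R^{-1})\quad(R\geq2).$$
By (\ref{poinc}) and (\ref{phi}) there is a K\"ahler form $\beta$ on $Q$ for which the $u_j$ are $\beta$-plurisubharmonic. They are $\le 0$, so they extend across the divisor $\ell=\infty$. We have $v_R=\chi(\ell)$ with $|\chi'|\leq C/\ell$ and $0\leq\chi''\leq C/\ell^2$. Enlarging $\beta$, we may therefore assume that all the $v_R$, and also $-\sqrt\ell$, are $\beta$-plurisubharmonic, and that
\begin{equation}\label{sqrt}
\beta+dd^c(-\sqrt\ell\,)\geq\tfrac14\,\ell^{-3/2}d\ell\wedge d^c\ell .
\end{equation}

We now work on the inverse image $Q_M$ of $M$, of dimension $N$; for i) take $M=Z$. The constants will not depend on $M$ or $R$. The function $v_R$ is bounded, so its Monge--Amp\`ere measure does not charge the divisor. Outside the divisor
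$$|v_R|\,(\beta+dd^cv_R)^N\leq C\log\ell\ \big(\beta^N+\ell^{-2}d\ell\wedge d^c\ell\wedge\beta^{N-1}\big).$$
The left side of (\ref{sqrt}) has mass $\int\beta^N$. Hence
\begin{equation}\label{energy}
\int_{Q_M}|v_R|\,(\beta+dd^cv_R)^N\leq C\int_{Q_M}\log\ell\ \beta^N\leq C\int_M\log\ell\ \kappa^d .
\end{equation}

Recall the inequality of Guedj and Zeriahi ([GZ], Lemma 2.3): if $v\leq u\leq0$ are bounded $\beta$-plurisubharmonic functions on a compact K\"ahler manifold of dimension $N$, then
$$\int|u|(\beta+dd^cu)^N\leq2^N\int|v|(\beta+dd^cv)^N .$$
Put $u_{j,R}=\max(u_j,v_R)$, and apply it to $v=v_R$ and $u=(m+2)^{-1}\sum_{j=0}^mu_{j,R}$. The current $(m+2)(\beta+dd^cu)$ is the sum of $\beta$ and of the $\beta+dd^cu_{j,R}$. If $\Pi_R$ is any product of $r$ of the latter currents, we deduce from (\ref{energy}) that
\begin{equation}\label{mixed}
\int_{Q_M}|u_{0,R}|\,\Pi_R\,\beta^{N-r}\leq C\int_M\log\ell\ \kappa^d .
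\end{equation}

Since $u_j\geq-2ck\log\ell$, we have $u_{j,R}=u_j$ on any compact set disjoint from the divisor, once $R$ is large. So (\ref{mixed}) also holds for $|u_0|$ and the corresponding product $\Pi$ of the forms $\beta+dd^cu_j$, integrated outside the divisor. Now
$$|\varphi_j|\leq|u_0|,\qquad a_j=a_{0,j}+(\beta+dd^cu_j)-(\beta+dd^cu_0).$$
Each term (\ref{terms}) is thus $\varphi_j$ times a sum of strongly positive forms $\Pi$, with coefficients which are smooth closed forms on $Q$. This proves ii).

On the set $\ell>A$ the function $|u_{0,R}|$ is uniformly large when $A$ and $R$ are large. By (\ref{mixed}) the mass of $\Pi_R$ on this set is then small. Hence $\Pi_R$ tends to the extension of $\Pi$ by zero. That extension is therefore integrable, closed, and cohomologous to $\beta^r$. Taking direct images we get i). \qd

\nr{Corollary 1.} {\it For each of the bundles in Theorem 2, every rational polynomial in the Chern forms of the $L^2$-metric is integrable on $\Y$. It defines a closed current, whose class is that of an algebraic cycle with rational coefficients.}

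\smallskip
Indeed, this current is $(\deg\mu)^{-1}\mu_*$ of the one in Proposition 2 i).

\sect{6. Analytic torsion forms}

\nr{6.1.} We return to varieties over $K$. Let $f:X\to Y$ be smooth, with connected fibers of dimension $n$, and let $E$ be a bundle on $X$ whose direct images are locally free. Choose hermitian models of $E$ and $Tf$. Assume that the metric $h_f$ is, on each $X_t$, the restriction of a K\"ahler metric; a K\"ahler form on any model of $X$ gives an example. Let $T_t$ be the Bismut--K\"ohler form of $X_t\to Y_t$. We make the hypothesis

\smallskip
$(*)$ for each $q$, the bundle $R^qf_*E$ with its $L^2$-metric, or its dual, has a tame extension.

\smallskip\noindent
By Theorem 2 this holds whenever $R^qf_*E=0$ for $0<q<n$, hence for every $f$-acyclic bundle and whenever $n=1$. It also holds in the situation of Theorem 2 ii).

Choose one map $\mu:Z\to\Y$ for all $q$, where $Z$ is a model of its generic fiber. Let $\F^q$ be the resulting extension of $\mu^*R^qf_*E$. We regard it as the {\it non-archimedean $L^2$-metric}; for $q=0$ it is given by the algebraic construction of 4.3 and 4.4. Choose any hermitian models $h^q$ of the $R^qf_*E$, and define
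\begin{equation}\label{thetaL}
\theta_{L^2}=\theta(h_f,h^\bullet)-\frac1{\deg\mu}\sum_q(-1)^q\mu_*\wt\ch(\F^q,\mu^*h^q).
\end{equation}
This current does not depend on the $h^q$, by (\ref{thetah}) and the cocycle relation. It does not depend on $\mu$, by the uniqueness in 4.1.

\nr{Theorem 3.} {\it i) For every test form $\omega$ on $Y$,}
$$\int_{Y_t}T_t\,\omega=\langle\theta_{L^2},\omega\rangle\log|t|^{-2}+O(\log\log|t|^{-1}).$$

{\it ii) Assume that $E$ is $f$-acyclic, and that $h_f$ is induced by a K\"ahler form on a model which carries the hermitian model of $E$. Then the error term is $O(1)$.}

\nr{6.2.} To prove i), let $h^q_0$ be a smooth metric on $\F^q$. By (T3) and (T4),
\begin{equation}\label{split}
T_t=T_t(h_f,h^\bullet)-\frac1{\deg\mu}\sum_q(-1)^q\mu_*\Big(\wt\ch(h^q_0,\mu^*h^q)+\wt\ch(\mu^*h^q_{L^2},h^q_0)\Big).
\end{equation}
If we omit the classes $\wt\ch(\mu^*h^q_{L^2},h^q_0)$, the right side converges to $\theta_{L^2}$, by Theorem 1 and Proposition 1.

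To bound the omitted classes, apply Proposition 2 ii) to $M=Z_t$. Passing to the dual bundle only changes the signs of the components of $\wt\ch$, so both cases of $(*)$ are covered. The volume of $Z_t$ is constant, and $\int_{Z_t}\ell\,\kappa^d=O(\log|t|^{-1})$ by Lemma 2. By concavity of the logarithm,
$$\int_{Z_t}\log\ell\ \kappa^d=O(\log\log|t|^{-1}),$$
and i) follows.

In case ii), let $\kappa_\X$ be the K\"ahler form, so that $\|u\|^2=\int_{X_y}|u|^2\kappa_\X^n$ up to a constant. The mean value inequality on complex submanifolds of a ball shows that $\|u\|$ is equivalent to $\sup_{X_y}|u|$, uniformly in $y$. Apply the last two paragraphs of 4.4, taking for $\V$ the inverse image of $\E$. We find that the function $\varphi$ of 5.2 is bounded. Furthermore
$$dd^c\|u\|^2\geq-C f_*(|u|^2\kappa_\X^{n+1})\geq-C\,\|u\|^2f_*(\kappa_\X^{n+1}).$$
Hence, over $Z_t$, the $\varphi_j$ are plurisubharmonic for the K\"ahler form $\beta'=\beta+Cf_*(\kappa_\X^{n+1})$, whose volume does not depend on $t$. Writing $a_j=a_{0,j}+(\beta'+dd^c\varphi_j)-\beta'$, we see that the integrals of the terms (\ref{terms}) against $\omega$ are bounded. This proves ii).

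\nr{6.3.} Finally let $S$ be a projective manifold of any dimension, and $K$ its function field. A model is now any projective manifold over $S$ with the given generic fiber. Let $f:X\to Y$ be a map of varieties over $K$, with $Y$ geometrically connected. Choose hermitian models of $E$ and $Tf$, and a closed form $\omega$ on a model of $Y$. Equip $Rf_*E$ either with a hermitian model or, under the hypotheses of 6.1, with the $L^2$-metrics. On a small enough dense open set $U\subset S$ we get a function
$$\tau(s)=\int_{Y_s}T_s\,\omega .$$
If $\Gamma$ is a pointed curve with a map to $S$ whose image meets $U$, these data pull back to those of 3.3 or 6.1. Let $\theta_\Gamma$ be the corresponding current (\ref{thetah}) or (\ref{thetaL}).

\nr{Theorem 4.} {\it There are a smooth modification $S'\to S$, a divisor $\Delta=\sum\Delta_i$ on $S'$ with simple normal crossings, and real numbers $b_i$ with the following properties.}

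{\it i) Near a point where $\Delta$ is given by $z_1\cdots z_r=0$, the function}
$$\tau-\sum_{i=1}^rb_i\log|z_i|^{-2}$$
{\it extends continuously in the case of a hermitian model, and is $O(\log\log|z_1\cdots z_r|^{-1})$ in the case of the $L^2$-metrics.}

{\it ii) If $\Gamma$ is transverse to $\Delta_i$ at a general point, then $b_i=\langle\theta_\Gamma,\omega\rangle$. In particular $b_i$ is rational when the class of $\omega$ is.}

\nr{6.4.} To prove this, consider a continuous function $u$ on $U$ with two properties. First, $dd^cu$ is on $U$ a sum of direct images of closed forms on projective manifolds dominating $S$. Second, $u=O(\log|t|^{-1})$ along every pointed curve meeting $U$. We claim that $u$ satisfies i), with a continuous remainder.

Choose $S'$ flattening all these manifolds, and such that the complement of $U$ in $S'$ lies in a divisor $\Delta$ with simple normal crossings. By Lemma 1, near a point of $\Delta$ the function $u$ is the sum of a continuous function and of a function which is pluriharmonic off $\Delta$. The latter can be written
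$$\sum b_i\log|z_i|^{-2}+{\rm Re}\,G,$$
with $G$ holomorphic off $\Delta$. Take the coordinates to be algebraic. On each punctured coordinate disc transverse to $\Delta$, the function ${\rm Re}\,G$ grows at most logarithmically, so $G$ has a removable singularity. Hence the Laurent series of $G$ has no negative term, and the claim follows.

After shrinking $U$, the claim applies to the following functions:

\smallskip
a) $\int_{Y_s}T_s(h_f,h)\,\omega$ for a hermitian model $h$, by (T1), (T2) and Theorem 1;

b) $\int_{Z_s}\wt\ch(h^q_0,\mu^*h^q)\,\mu^*\omega$, by Proposition 1;

c) $\int_{Z_s}\ell\,\kappa^d$, by the Poincar\'e--Lelong formula and Lemma 2.

\smallskip\noindent
Case a) proves i) for hermitian models. For the $L^2$-metrics we use (\ref{split}). Its first terms are given by a) and b). The last one is $O(\log\log|z_1\cdots z_r|^{-1})$ by c) and Proposition 2 ii), whose constant does not depend on $M=Z_s$. Restricting i) to $\Gamma$ and comparing with Theorem 1 or Theorem 3, we get ii).

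\nr{6.5.} Here is the simplest example. Let $Y={\rm Spec}(K)$, and let $\X$ be a semistable model of a curve, with $\delta$ nodes on $\X_0$. Take $E=\Oc$, and a K\"ahler form on $\X$. The non-archimedean $L^2$-metrics are given by $R\uf_*\Oc_\X$. On the blow-up of the nodes, with exceptional divisor $N$, the metric $h_f$ is given by the line bundle $\omega_{\uf}^{-1}(N)$. Since $N^2=-\delta$, and each node contributes $1$ to $c_2(T\uf)$, formula (\ref{thetah}) gives
$$\langle\theta_{L^2},1\rangle=\frac{N^2-\delta}{12}=-\frac\delta6 .$$
Here $T_t$ is the logarithm of the regularized determinant of the Laplacian of $X_t$. We recover the known value $\frac\delta3\log|t|$ of its leading term (compare [BB], [Y2]).

\bigskip\bigskip
\centerline{\bf References}
\begin{description}\small
\item[{[AK]}] D. Abramovich, K. Karu: Weak semistable reduction in characteristic 0, {\it Invent. Math.} {\bf 139}, 2000.
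\item[{[ALT]}] K. Adiprasito, G. Liu, M. Temkin: Semistable reduction in characteristic 0, arXiv:1810.03131.
\item[{[Bi]}] J.-M. Bismut: Quillen metrics and singular fibres in arbitrary relative dimension, {\it J. Algebraic Geom.} {\bf 6}, 1997.
\item[{[BB]}] J.-M. Bismut, J.-B. Bost: Fibr\'es d\'eterminants, m\'etriques de Quillen et d\'eg\'en\'erescence des courbes, {\it Acta Math.} {\bf 165}, 1990.
\item[{[BiGS]}] J.-M. Bismut, H. Gillet, C. Soul\'e: Analytic torsion and holomorphic determinant bundles I, {\it Comm. Math. Phys.} {\bf 115}, 1988.
\item[{[BK]}] J.-M. Bismut, K. K\"ohler: Higher analytic torsion forms for direct images and anomaly formulas, {\it J. Algebraic Geom.} {\bf 1}, 1992.
\item[{[BGS]}] S. Bloch, H. Gillet, C. Soul\'e: Non-archimedean Arakelov theory, {\it J. Algebraic Geom.} {\bf 4}, 1995.
\item[{[BBHJ]}] A. Botero, J. I. Burgos Gil, D. Holmes, R. de Jong: Chern--Weil and Hilbert--Samuel formulae for singular hermitian line bundles, {\it Doc. Math.} {\bf 27}, 2022.
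\item[{[BHJ]}] S. Boucksom, T. Hisamoto, M. Jonsson: Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry, {\it J. Eur. Math. Soc.} {\bf 21}, 2019.
\item[{[BFL1]}] J. I. Burgos Gil, G. Freixas i Montplet, R. Li\c tcanu: Hermitian structures on the derived category of coherent sheaves, {\it J. Math. Pures Appl.} {\bf 97}, 2012.
\item[{[BFL2]}] J. I. Burgos Gil, G. Freixas i Montplet, R. Li\c tcanu: Generalized holomorphic analytic torsion, {\it J. Eur. Math. Soc.} {\bf 16}, 2014; \S\S7--8 of arXiv:1011.3702.
\item[{[EF]}] D. Eriksson, G. Freixas i Montplet: The Deligne--Riemann--Roch isomorphism, preprint, 2025.
\item[{[EFM]}] D. Eriksson, G. Freixas i Montplet, C. Mourougane: BCOV invariants of Calabi--Yau manifolds and degenerations of Hodge structures, {\it Duke Math. J.} {\bf 170}, 2021.
\item[{[Fa]}] C. Favre: Degeneration of endomorphisms of the complex projective space in the hybrid space, {\it J. Inst. Math. Jussieu} {\bf 19}, 2020.
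\item[{[GS1]}] H. Gillet, C. Soul\'e: Characteristic classes for algebraic vector bundles with hermitian metric, {\it Annals of Math.} {\bf 131}, 1990.
\item[{[GS2]}] H. Gillet, C. Soul\'e: Direct images in non-archimedean Arakelov theory, {\it Ann. Inst. Fourier} {\bf 50}, 2000 (numbering of the 1999 arXiv version).
\item[{[GZ]}] V. Guedj, A. Zeriahi: The weighted Monge--Amp\`ere energy of quasiplurisubharmonic functions, {\it J. Funct. Anal.} {\bf 250}, 2007.
\item[{[Ko]}] J. Koll\'ar: Subadditivity of the Kodaira dimension: fibers of general type, {\it Adv. Stud. Pure Math.} {\bf 10}, 1987.
\item[{[LRRS]}] R. L\"ark\"ang, H. Raufi, J. Ruppenthal, M. Sera: Chern forms of singular metrics on vector bundles, {\it Adv. Math.} {\bf 326}, 2018.
\item[{[Mo]}] A. Moriwaki: The continuity of Deligne's pairing, {\it Internat. Math. Res. Notices}, 1999.
\item[{[Mou]}] C. Mourougane: Computations of Bott--Chern classes on $\Pb(E)$, {\it Duke Math. J.} {\bf 124}, 2004.
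\item[{[MT]}] C. Mourougane, S. Takayama: Hodge metrics and the curvature of higher direct images, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 41}, 2008.
\item[{[Mu]}] D. Mumford: Hirzebruch's proportionality theorem in the non-compact case, {\it Invent. Math.} {\bf 42}, 1977.
\item[{[N]}] Y. Nakayama: Asymptotics of local height pairing without Hodge conjecture, arXiv:2610.30574.
\item[{[Ta]}] S. Takayama: Asymptotic expansions of fiber integrals over higher-dimensional bases, {\it J. Reine Angew. Math.} {\bf 773}, 2021.
\item[{[Tk]}] K. Takegoshi: Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper K\"ahler morphisms, {\it Math. Ann.} {\bf 303}, 1995.
\item[{[Y1]}] K.-I. Yoshikawa: On the singularity of Quillen metrics, {\it Math. Ann.} {\bf 337}, 2007.
\item[{[Y2]}] K.-I. Yoshikawa: On the behavior of analytic torsion for twisted canonical bundles under degenerations, arXiv:2602.14797.
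\end{description}

\end{document}
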